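\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem*{conjecture}{Conjecture}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\A{\mathbb A}
\def\cO{\mathcal O}\def\cM{\mathcal M}\def\fc{\mathfrak c}
\def\hw{h_{\mathrm{st}}}
\DeclareMathOperator{\poly}{Poly}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\an}{an}

\begin{document}

\title[Unlikely intersections in the space of polynomials]{Unlikely intersections with special subvarieties in the space of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove finiteness theorems of Zilber--Pink type in the moduli space of polynomials of any degree $d\ge5$. Let $C$ be a curve defined over $\bar\Q$ which lies in no proper special subvariety. Outside a finite subset of $C$, the number of critical points in a single grand orbit is bounded by an absolute constant $\kappa$. Hence $C$ meets the union of all special subvarieties of dimension less than $(d-2)/\kappa$ in a finite set.

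For special subvarieties on which a critical point is pre-periodic, we show that $\kappa$ can be replaced by $2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The moduli space $\poly_d$ of complex polynomials of degree $d$ is an affine variety of dimension $d-1$. An irreducible subvariety is \emph{special} when post-critically finite polynomials are Zariski dense in it. Baker and DeMarco \cite{BD} conjectured that special subvarieties are cut out by relations between critical orbits. This dynamical Andr\'e--Oort conjecture was proved for cubic polynomials by Favre and Gauthier \cite{FG1} and by Ghioca and Ye \cite{GY}, then for curves \cite{FG3,JX1}, and very recently in all dimensions by Ji and Xie \cite{JX2}. Call points $a_1,\dots,a_r$ \emph{independent} if the orbit of $(a_1,\dots,a_r)$ under $P\times\dots\times P$ is Zariski dense in $\A^r$. Then $Z$ is special if and only if at most $\dim Z$ critical points are independent at its generic point.

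With the special subvarieties identified, one can ask how they meet the other ones. The analogy with tori \cite{BMZ} and with products of modular curves \cite{HP} suggests the following Zilber--Pink statement.

\begin{conjecture}
An irreducible curve $C\subset\poly_d$ which lies in no proper special subvariety meets the union of all special subvarieties of codimension at least $2$ in a finite set.
\end{conjecture}

Up to symmetries, a critical relation says either that a critical point is pre-periodic, or that two critical orbits collide: $P^m(c)=P^n(c')$. Parameters with two pre-periodic critical points have small height, and they are controlled by equidistribution \cite{FG3,JX2}. The same tool applies to orbits landing on a prescribed target, see e.g.\ \cite{GS}. It does not apply to collisions with $m-n$ bounded, because the heights of $c$ and $c'$ then stay away from $0$. Even the boundedness of these heights is an open conjecture \cite{DGK}.

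Here is our main result.

\begin{Theorem}\label{tm:A}
There exists an absolute constant $\kappa$ with the following property. Let $d\ge5$, and let $C\subset\poly_d$ be an irreducible curve defined over $\bar\Q$ which lies in no proper special subvariety. Then only finitely many polynomials in $C$ have $\kappa$ critical points in the same grand orbit.

Consequently, $C$ meets the union of all special subvarieties of dimension less than $(d-2)/\kappa$ in a finite set.
\end{Theorem}

In large degree, such a curve therefore contains only finitely many points lying on special curves. The constant improves when one of the relations is of the first kind.

\begin{Theorem}\label{tm:B}
Let $d\ge5$ and $C$ be as above. Only finitely many polynomials in $C$ have a pre-periodic critical point and three other critical points in the same grand orbit.

Consequently, $C$ has finite intersection with the union of all special subvarieties of dimension less than $(d-2)/2$ on which some critical point is persistently pre-periodic.
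\end{Theorem}

Theorem~\ref{tm:A} follows from a statement on arbitrary marked points, which has content in every degree $d\ge5$.

\begin{Theorem}\label{tm:C}
Let $P$ be a non-isotrivial family of polynomials of degree $d\ge5$, parameterized by a curve over $\bar\Q$, whose generic member has $d-1$ distinct critical values. Given $\kappa$ pairwise independent marked points defined over $\bar\Q$, there are only finitely many parameters at which they all lie in the same grand orbit.
\end{Theorem}

For a fixed polynomial, related problems were treated by Ghioca and Nguyen \cite{GN}, who intersect with \emph{periodic} subvarieties of $(\mathbb P^1)^n$, and by Schmidt \cite{Sc}, who studies the small orbit of a \emph{fixed} point. In our situation the polynomial and the orbit both move, so that the places at which the orbit escapes vary with the parameter.

\medskip

The proofs consist in counting these places in two ways. Suppose that several marked points merge after about $n$ iterations at a parameter $t$. At a place where they escape, the ratios of their B\"ottcher coordinates are roots of unity. In other words, a suitable iterate of the tuple is very close to a point at infinity of the curve $\{P_t^k(Y_0)=\dots=P_t^k(Y_r)\}$.

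If there were few such places, most points at infinity would never be approached. We rule this out in \S\ref{sec:lower}, by Runge's method when the collisions occur at nearly the same time, and by the method of Thue and Siegel otherwise. One outcome is the following lower bound, in which $K$ is a field of definition of the family and $h\ge1$ is a height on the curve.

\begin{Theorem}\label{tm:D}
Let $P$ be as in Theorem~\ref{tm:C}, and let $a_0,a_1,a_2$ be pairwise independent marked points. There exists $c>0$ such that
\[[K(t):K]\,h(t)\ge c\,d^{n/75}\]
whenever the points $P_t^n(a_i(t))$ are pairwise distinct and the points $P_t^N(a_i(t))$ are all equal for some $N$.
\end{Theorem}

In the other direction, we show in \S\ref{sec:upper} that there are at most about $d^{2n/3}$ escaping places, apart from those at which the roots of unity satisfy one of finitely many multiplicative relations. For eleven orbits merging at nearly the same time, the two counts contradict each other. Theorem~\ref{tm:C} is reduced to this case in \S\ref{sec:proofs}. When a critical point is pre-periodic, we prove in \S\ref{sec:small} that a definite part of the height comes from the places above a single prime, and three orbits are then enough.

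Our use of Runge's method is modelled on Bombieri \cite{Bo2} and on Bilu and Parent \cite{BP}. Auxiliary polynomials in B\"ottcher coordinates were used by Nguyen \cite{Ng} and Xie \cite{Xi}, and the local Galois action on the above roots of unity is exploited in \cite{Sc}. The count of large primes adapts the $G$-function method \cite{Bo1}, and is close in spirit to \cite{BCZ}.

\medskip

We do not prove the conjecture in full. Our value of $\kappa$ is very large, and we have not tried to optimize it. Our method does not compare collisions taking place in different grand orbits, since these may escape at different places. The assumption $d\ge5$ comes from a theorem of K\"onig, Neftin and Rosenberg \cite{KNR} on monodromy groups.

\section{B\"ottcher coordinates and collisions}\label{sec:basics}

We fix a number field $K$ and a smooth geometrically irreducible affine curve $C$ over $K$, with completion $\bar C$. We assume that its branches at infinity, i.e.\ the points of $\bar C\setminus C$, are $K$-rational. We also fix a non-isotrivial monic polynomial $P\in K[C][z]$ of degree $d\ge5$ such that every $P_t$ has $d-1$ distinct critical values. A \emph{marked point} is an element of $K[C]$. Any family as in Theorem~\ref{tm:C} takes this form after passing to a finite cover, removing finitely many parameters and conjugating.

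Constants implied by $\ll$ and $O(\cdot)$ depend only on the family, on the marked points, and on the auxiliary data $r,M,\theta,\eta,v$ fixed below.

\subsection{The B\"ottcher coordinate}
For a place $w$ of a number field $L$, the norm $|\cdot|_w$ extends a standard norm on $\Q$, and $n_w:=[L_w:\Q_w]/[L:\Q]$. Sums $\sum_w n_w(\cdots)$ are computed in any number field containing the data. For a polynomial $Q$ we write $|Q|_w$ for the largest norm of its coefficients, and $\hw(Q):=\sum_wn_w\log|Q|_w$. We also write $\hw$ for the Weil height on $\bar\Q$.

Choose generators $u_i$ of $K[C]$ which include the non-zero coefficients of $P$, and set
\[\rho_w(t):=\log\max_i\{1,|u_i(t)|_w\}+\gamma_w,\qquad h(t):=\sum_wn_w\rho_w(t).\]
Here $\gamma_w\ge1$ is a large constant depending on $d$ if $w$ is Archimedean or divides $d$, and $\gamma_w=0$ otherwise. Thus $h\ge1$.

Let $g:=\lim d^{-n}\log^+|P_t^n|_w$ be the Green function. Let
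\[\varphi(z)=z\Big(1+\sum_{k\ge1}\varphi_kz^{-k}\Big),\qquad \psi(u)=u\Big(1+\sum_{k\ge1}\psi_ku^{-k}\Big)\]
be the B\"ottcher coordinate of $P_t$ and its inverse. The following facts are standard, see \cite[\S2]{FG1} for $d=3$ and \cite[Chapter 2]{FG3} in general.

\begin{lemma}\label{lm:bott}
The coefficients $\varphi_k,\psi_k$ are polynomials of degree at most $k$ over $\Z[1/d]$ in the coefficients of $P$. If the constants $\gamma_w$ are large enough, then at every place:
\begin{enumerate}
\item $|\varphi_k|_w,|\psi_k|_w\le e^{k\rho_w}$;
\item $\big|g(z)-\log^+|z|_w\big|\le\rho_w$ for all $z$;
\item on $\{g>2\rho_w\}$, the map $\varphi$ is analytic in $(t,z)$, and $\log|\varphi|_w=g$, $\varphi\circ P=\varphi^d$, $\psi\circ\varphi=\mathrm{id}$.
\end{enumerate}
\end{lemma}

\subsection{Heights}
For a marked point $a$, let $g_{a,w}(t)$ be the Green function of $P_t$ evaluated at $a(t)$, and set $h_a:=\sum_wn_wg_{a,w}$. By Lemma~\ref{lm:bott}~(2),
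\begin{equation}\label{eq:heights}
|h_a(t)-\hw(a(t))|\le h(t)\quad\text{and}\quad h_a\ll h .
\end{equation}
We say that $a$ \emph{escapes} at a branch $\fc$ if the number
\[q_\fc(a):=\lim d^{-n}\max\{0,-\ord_\fc P^n(a)\}\]
is positive.

\begin{theorem}[Favre--Gauthier \cite{FG2,FG3}]\label{tm:FG}
Suppose $a$ is not persistently pre-periodic. Then $\sum q_\fc(a)[\fc]$ is a non-zero $\Q$-divisor. If $s$ is a uniformizer at $\fc$, then $g_{a,v}+q_\fc(a)\log|s|_v$ extends continuously to $\fc$ for every place $v$. The functions $g_{a,v}$ define a semi-positive adelic metrization $\bar L_a$ of this divisor, whose height function on $C$ is $h_a$.
\end{theorem}

In particular $h\ll h_a+1$. Suppose now that $a$ and $b$ are independent. The relative Bogomolov theorem \cite[Theorem 1.4]{JX2}, applied to the graph of $(a,b)$, says that $h_a+h_b$ is bounded below by a positive constant outside a finite set. Hence there exists $\varepsilon>0$ such that
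\begin{equation}\label{eq:bogo}
h_a+h_b\ge\varepsilon h\quad\text{outside a finite subset of }C(\bar K).
\end{equation}

\subsection{Collisions and escaping places}\label{sec:coll}
We say that $a_0,\dots,a_r$ \emph{collide} at $t\in C(\bar K)$ if $P_t^n(a_0(t))=\dots=P_t^n(a_r(t))$ for some $n$. The \emph{depth} of a pair $(a_i,a_j)$ is the least $n$ such that $P^n_t(a_i(t))=P_t^n(a_j(t))$. Depths satisfy the ultrametric inequality. At such a parameter, $g_w:=g_{a_i,w}(t)$ does not depend on $i$.

A place $w$ of $K(t)$ is \emph{escaping} if $g_w>3\rho_w(t)$. The \emph{mass} of a set $W$ of escaping places is
\[m(W):=\sum_{w\in W}n_wg_w.\]
For each extension of an escaping place to $\bar K$, we may form
\[\zeta_i:=\varphi(a_i(t))/\varphi(a_0(t)),\qquad 0\le i\le r.\]
By Lemma~\ref{lm:bott}~(3), we have $(\zeta_i/\zeta_j)^{d^n}=1$ if and only if $n$ is at least the depth of $(a_i,a_j)$. So $\zeta=(\zeta_i)$ is a tuple of roots of unity in $\bar K$. Two extensions of $w$ give Galois conjugate tuples, which generate the same group. It follows that the set $\Sigma(W)$ of all tuples arising from $W$ is \emph{contained in a union of $\#W$ cyclic groups}.

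\begin{lemma}\label{lm:normal}
Let $a_0,\dots,a_r$ be pairwise independent, and let $(t_j)$ be a sequence of distinct parameters at which they lie in one grand orbit. After extracting a subsequence, discarding at most one of the points, and replacing each of the others by an iterate, the following holds. The points collide at $t_j$, their depths tend to infinity, and the set of all escaping places has mass at least $h(t_j)$.

No point needs to be discarded if $h_c(t_j)\to0$ for a marked point $c$ which is independent of each $a_i$.
\end{lemma}

\begin{proof}
By \eqref{eq:bogo}, after extracting and discarding as allowed, we have $h_{a_i}(t_j)\gg h(t_j)$ for all $i$. A relation $P^m(a_i)=P^n(a_0)$ at $t_j$ gives $h_{a_i}=d^{n-m}h_{a_0}$, so $n-m$ is bounded by \eqref{eq:heights}. We may assume that it is constant, and then that it is zero by passing to iterates. Iterating further, we get $h_{a_0}(t_j)\ge4h(t_j)$. The non-escaping places contribute at most $3h(t_j)$ to this height. Finally, each value of a depth occurs at finitely many parameters, by independence.
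\end{proof}

\begin{lemma}\label{lm:trivial}
Suppose that $a_0$ and $a_1$ are independent and collide at $t$ with depth $\nu$. Then
\[\#\{\text{escaping places}\}\ll[K(t):K]\,h(t)\ll d^\nu.\]
\end{lemma}

\begin{proof}
There are $O([K(t):K])$ places with $\gamma_w\ne0$. At any other escaping place we have $g_w=\log|a_0(t)|_w>0$, so that $n_wg_w\ge(\log2)/[K(t):\Q]$. The first inequality then follows from \eqref{eq:heights}.

Pick $u$ such that $K[C]$ is finite over $K[u]$. By Lemma~\ref{lm:bott}~(2), the norm of $P^\nu(a_0)-P^\nu(a_1)$ is a non-zero polynomial in $K[u]$ whose degree and height are $O(d^\nu)$. It vanishes at $u(t)$, hence $[K(u(t)):K]\,(1+\hw(u(t)))\ll d^\nu$. This gives the second inequality.
\end{proof}

\section{Colliding orbits escape at many places}\label{sec:lower}

In this section we fix marked points $a_0,\dots,a_r$ and a number $\theta>0$. We let $t$ be a parameter at which they collide, and $W$ a set of escaping places such that
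\[m(W)\ge\theta\,h(t).\]
We drop $t$ from the notation. Our aim is the following.

\begin{theorem}\label{tm:lower}
If $r=2$ and the three depths are at least $n$, then $\#W\gg d^{n/75}$.
\end{theorem}

It results from two propositions, in which $k$ is an integer larger than a suitable constant.

\begin{proposition}\label{pr:runge}
Suppose that all depths lie in $[n-\ell,n]$, where $0\le\ell<k\le n/(r+3)$. Then
\[\#\big\{\zeta^{d^{n-k}},\ \zeta\in\Sigma(W)\big\}\gg d^{r(k-\ell)}.\]
\end{proposition}

\begin{proposition}\label{pr:thue}
Suppose that $(a_0,a_1)$ has depth $n\ge8k$, and that $(a_0,a_2)$ has depth $n'\ge n+7k$. Then $\#W\gg d^k$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{tm:lower}]
We may suppose that the least depth is that of $(a_0,a_1)$, and that it equals $n$. The two other depths then have a common value $n'\ge n$. Set $k:=\lfloor n/75\rfloor$. We may assume that $k$ is large, since $W\ne\emptyset$.

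If $n'\ge n+7k$, we apply Proposition~\ref{pr:thue}. Otherwise we apply Proposition~\ref{pr:runge} with $(n',7k,15k)$ in place of $(n,\ell,k)$. It gives $\gg d^{16k}$ tuples of order dividing $d^{15k}$. A cyclic group contains at most $d^{15k}$ of them, so $\#W\gg d^k$.
\end{proof}

\subsection{The auxiliary polynomial}
Consider a block of variables $Y_0,\dots,Y_r$ of weight $1$, and possibly a second block $Y'_0,\dots,Y'_r$ of integral weight $\lambda\ge1$. Let $\cM$ be a set of monomials of weight at most $\Lambda$. Set $V:=\Lambda$ if there is one block. If there are two, assume $\Lambda\ge\lambda$ and set $V:=\Lambda^2/\lambda$.

\begin{lemma}\label{lm:aux}
Let $M\ge1$ be an integer. Let $\Sigma$ be a non-empty finite set of tuples $(\zeta,\zeta')$ of roots of unity, with one entry for each variable, such that
\[\#\cM\ge2(M+3)^2\,V\,\#\Sigma.\]
Then there is a non-zero $\bar K$-linear combination $Q$ of the monomials in $\cM$, with $\hw(Q)\ll\Lambda h$, which satisfies the following at every place $w$ of $\bar K$ and for every $T\ge0$.
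\begin{enumerate}
\item If $\log^+|y_i|_w\le T+2\rho_w$ and $\log^+|y'_i|_w\le\lambda T+2\rho_w$, then
\[\log|Q(y,y')|_w\le\log|Q|_w+O(\Lambda\rho_w)+\Lambda T.\]
\item Suppose that $T>10\rho_w$, and that $\log|u|_w$ and $\log|u'|_w$ are within $3\rho_w$ of $T$ and $\lambda T$ respectively. If $y_i=\psi(\zeta_iu)$ and $y_i'=\psi(\zeta'_iu')$ with $(\zeta,\zeta')\in\Sigma$, then
\[\log|Q(y,y')|_w\le\log|Q|_w+O(\Lambda\rho_w)-M\Lambda T.\]
\end{enumerate}
\end{lemma}

\begin{proof}
We treat the case of two blocks; for one block, delete the primed variables. Assertion (1) holds for any $Q$, because $\#\cM\le e^{O(\Lambda)}$ and $\rho_w\ge1$ at Archimedean places.

Take a monomial of degree $i$ in the first block and $i'$ in the second. The substitution in (2) turns it into a series
\[\sum_{j,j'\ge0}c_{jj'}\,u^{i-j}\,u'^{\,i'-j'},\qquad \log|c_{jj'}|_w\le2\rho_w(\Lambda+j+j'),\]
by Lemma~\ref{lm:bott}~(1). For each element of $\Sigma$, we require the series attached to $Q$ to have no term $u^eu'^{\,e'}$ of weight $e+\lambda e'>-M\Lambda$. For such a term, both $e$ and $\lambda e'$ lie in $[-(M+1)\Lambda,\Lambda]$. We thus impose at most $(M+3)^2V\#\Sigma$ linear equations. They only involve coefficients with $j+j'\le(M+1)\Lambda$, so each has height $O(\Lambda h)$.

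The space of solutions has dimension $\delta\ge\#\cM/2$ and height $O(\delta\Lambda h)$. By the absolute Siegel lemma \cite[Lemme 4.7]{DP}, a subspace of dimension $\delta$ and height $H$ contains a non-zero algebraic vector of height at most $H/\delta+\frac12\log\delta+1$. This yields $Q$.

Any remaining term has weight $-M\Lambda-m$ with $m\ge0$, and then $j+j'\le(M+1)\Lambda+m$. Under the assumptions of (2), its norm is at most
\[|Q|_w\,e^{5\rho_w(\Lambda+j+j')-(M\Lambda+m)T}\le|Q|_w\,e^{O(\Lambda\rho_w)-M\Lambda T-mT/2}.\]
For each $m$ there are at most $\#\cM\cdot((M+1)\Lambda+m+1)$ such terms, and summing gives (2).
\end{proof}

By \eqref{eq:heights}, we may fix $M$ independently of $t$ such that
\begin{equation}\label{eq:M}
h_{a_0}-M\,m(W)\le-h.
\end{equation}

We shall evaluate $Q$ on the curve
\[X_k:=\{P^k(Y_0)=\dots=P^k(Y_r)\}\subset\A^{r+1}.\]
Each of its irreducible components is finite over the $Y_0$-line, of degree at most $d^{kr}$. All coordinates have the same Green function on $X_k$, so that
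\begin{equation}\label{eq:onX}
\log^+|Y_i|_w\le\log^+|Y_0|_w+2\rho_w\quad\text{on }X_k .
\end{equation}

\begin{lemma}\label{lm:mono}
Let $0\le\ell<k$, and let $X$ be a component of $X_k$ on which the functions $P^{k-\ell-1}(Y_i)$ are pairwise distinct. Then no non-zero polynomial of degree less than $d^{k-\ell-1}$ in each of $Y_1,\dots,Y_r$ vanishes identically on $X$.
\end{lemma}

\begin{proof}
Let $G_j$ be the Galois group of $P^j(Y)-\tau$ over $\bar K(\tau)$. The group $G_1$ is transitive and generated by transpositions, so $G_1=S_d$. Since $d\ge5$, the kernel of $G_{j+1}\to G_j$ contains the product of $d^j$ copies of $A_d$, one for each fiber of $P$ above $P^{-j}(\tau)$. This is the main result of \cite{KNR}, which is valid over any field of characteristic $0$ (see Theorem 1.1 there and the discussion following it).

The generic point of $X$ is a tuple $(y_i)$ in $P^{-k}(\tau)$ whose images $z_i:=P^{k-\ell-1}(y_i)$ are distinct. Using the kernels one level at a time, we see that its $G_k$-orbit contains $\prod_iP^{-(k-\ell-1)}(z_i)$. A polynomial $Q$ as in the statement which vanishes on $X$ therefore satisfies $Q(y_0,Y_1,\dots,Y_r)=0$. As $y_0$ is transcendental, $Q=0$.
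\end{proof}

\subsection{Collisions at nearly the same time}
We prove Proposition~\ref{pr:runge}. Set
\[\Delta:=d^k,\qquad H:=d^{n-k}\ge\Delta^{r+2},\qquad B:=d^{k-\ell-1},\]
and $\Sigma:=\{\zeta^H,\ \zeta\in\Sigma(W)\}$. The point $y=(P^{n-k}(a_i))_i$ lies on a component $X$ of $X_k$. Since all depths are at least $n-\ell$, Lemma~\ref{lm:mono} applies to $X$.

Suppose that $\#\Sigma\le cB^r$ for a small enough constant $c$. We can then apply Lemma~\ref{lm:aux} to the $B^{r+1}$ monomials of degree less than $B$ in each variable, with $\Lambda=(r+1)B$. Take $T=Hg_w$. At the places above $W$ we use (2) with $u=\varphi(y_0)$, and elsewhere we use (1). By \eqref{eq:M},
\[\sum_wn_w\log|Q(y)|_w\le O(\Lambda h)-\Lambda Hh<0,\]
so $Q(y)=0$ by the product formula.

Let $R\in\bar K[Y_0]$ be the norm of $Q|_X$. It is non-zero by Lemma~\ref{lm:mono}, and $R(y_0)=0$. Its value at a point is a product of at most $\Delta^r$ values of $Q$. Bounding these on $\{|Y_0|_w\le1\}$ with \eqref{eq:onX}, we get $\hw(R)\ll\Delta^r\Lambda h$. Hence
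\[(\theta H-1)\,h\le\hw(y_0)\le\hw(R)+\log2\ll\Delta^{r+1}h.\]
This is impossible for large $k$.\qed

\subsection{Collisions at distant times}
We prove Proposition~\ref{pr:thue}. Set
\[\Delta:=d^k,\qquad B:=d^{k-1},\qquad H:=d^{n-k}\ge\Delta^7,\qquad\lambda:=d^{n'-n}\ge\Delta^7.\]
The points
\[(x,y):=\big(P^{n-k}(a_0),P^{n-k}(a_1)\big),\qquad(x',y'):=\big(P^{n'-k}(a_0),P^{n'-k}(a_2)\big)\]
lie on components $X$ and $X'$ of the plane curve $X_k$. Lemma~\ref{lm:mono} applies to both with $\ell=0$. Let $\Sigma$ be the set of tuples $(1,\zeta_1^H;1,\zeta_2^{\lambda H})$ with $\zeta\in\Sigma(W)$. Their order divides $\Delta$, so $\#\Sigma\le\Delta\,\#W$.

Suppose that $\#W\le c\Delta$ for a small enough constant $c$. We can then apply Lemma~\ref{lm:aux} to the $\lambda B^4$ monomials of degree less than $\lambda B$ in $Y_0$, and less than $B$ in each of $Y_1,Y_0',Y_1'$. Here $\Lambda=4\lambda B$ and $V=16\lambda B^2$.

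\smallskip

\noindent{\bf 1}. We first find a non-zero Taylor coefficient of low order. The critical values of $P^k$ have canonical height $O(\Delta h)$. The points $P^k(x)$ and $P^k(x')$ have canonical height at least $\theta H\Delta h$, so they are not among them. Hence $X_k$ is unramified above $x$ and $x'$. Let $Y(\tau)$ and $Y'(\tau')$ be its branches through $(x,y)$ and $(x',y')$, and set
\[F(\tau,\tau'):=Q\big(x+\tau,Y(\tau);\,x'+\tau',Y'(\tau')\big).\]

Let $R\in\bar K[Y_0,Y_0']$ be the norm of $Q|_{X\times X'}$. It is non-zero by Lemma~\ref{lm:mono}, and the series $F$ divides $R(x+\tau,x'+\tau')$. By \eqref{eq:onX}, the partial degrees of $R$ are at most $r_1:=2\lambda B\Delta^2$ and $r_2:=r_1/\lambda$, and $\hw(R)\ll r_1h$.

We use Roth's lemma \cite[Lemma 6.3.7]{BG}. It says that if $0<\sigma\le\frac12$ satisfies
\[r_2/r_1\le\sigma\quad\text{and}\quad\min\{r_1\hw(x),r_2\hw(x')\}\ge\sigma^{-1}(\hw(R)+8r_1),\]
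then $R$ has index at most $4\sqrt\sigma$ at $(x,x')$ with respect to $(r_1,r_2)$. The minimum is at least $r_1(\theta H-1)h$, so we may take $\sigma\ll\Delta^{-7}$. Thus some term $\xi\,\tau^m\tau'^{\,m'}$ of $F$ satisfies
\begin{equation}\label{eq:index}
\xi\ne0\quad\text{and}\quad m+\lambda m'\le4\sqrt\sigma\,r_1\ll\Lambda\Delta^{-3/2}.
\end{equation}

\smallskip

\noindent{\bf 2}. We now estimate $\xi$. By Lemma~\ref{lm:bott}~(2) and Cauchy's inequality, the Taylor coefficients of $P^k$ at $x$ and $y$ are bounded by
\[A_w:=\exp\big(c_1\Delta(Hg_w+\rho_w)\big),\]
where $c_1$ is a large constant. Set $J:=(P^k)'(y)\ne0$. By the implicit function theorem, after increasing $c_1$, the series $Y(\tau)$ converges and satisfies $|Y(\tau)-y|_w\le1$ on the disk
\[|\tau|_w<\epsilon_w:=(|J|_w/A_w)^2\le1.\]
The product formula for $J$ gives $\sum_wn_w\log\epsilon_w^{-1}\ll\Delta Hh$. In the same way $Y'(\tau')$ converges on disks of radii $\epsilon_w'\le1$, with $\sum_wn_w\log\epsilon_w'^{-1}\ll\Delta\lambda Hh$.

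On these bidisks, Lemma~\ref{lm:aux}~(1) bounds $F$, with $T=Hg_w$. Suppose that $w$ lies above $W$, and put $u:=\varphi(x+\tau)$. Then $\log|u|_w$ is within $3\rho_w$ of $T$. The analytic function $\varphi(Y(\tau))/u$ takes its values in the $\Delta$-th roots of unity, so it is constant and equal to $\zeta_1^H$. The same holds in the second block, and therefore Lemma~\ref{lm:aux}~(2) applies.

Cauchy's inequality, together with \eqref{eq:M} and \eqref{eq:index}, now gives
\begin{align*}
0=\sum_wn_w\log|\xi|_w&\le O(\Lambda h)-\Lambda Hh+O\big((m+\lambda m')\Delta Hh\big)\\
&\le\Lambda Hh\,\big(O(\Delta^{-1/2})-1\big).
\end{align*}
This is impossible for large $k$.\qed

\section{Escaping places are few}\label{sec:upper}

In this section we fix marked points $a_0,a_1,a_2$, and write $\Phi_i:=\varphi(a_i)/\varphi(a_0)$ wherever this makes sense. We let $t$ be a parameter at which they collide, with depths larger than a suitable constant. We denote by $n$ an upper bound for these depths, and set $N:=d^n$.

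Given a finite set $E\subset\Z^2\setminus\{0\}$, we call an escaping place \emph{degenerate} if $\zeta_1^{e_1}\zeta_2^{e_2}=1$ for some $e\in E$.

\begin{proposition}\label{pr:upper}
One can choose $E$, independently of $t$, such that the following holds. After discarding escaping places of total mass at most $\frac12$, only $O(nN^{2/3})$ of the remaining ones are non-degenerate.
\end{proposition}

We separate the fixed places from the large primes.

\begin{lemma}\label{lm:fixed}
Fix a place $v$ of $K$ and $\eta>0$, and consider the escaping places $w\mid v$ with $g_w\ge\eta$.
\begin{enumerate}
\item If $v$ is finite, their number is $O(\nu^d)$, where $\nu$ is the depth of $(a_0,a_1)$.
\item If $v$ is Archimedean, then for a suitable $E$ only $O(N^{2/3})$ of them are non-degenerate.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lm:large}
There exist a finite set $S$ of places of $K$ and a set $E$ such that only $O(nN^{2/3})$ non-degenerate escaping places lie outside $S$.
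\end{lemma}

The proposition follows by discarding the places above $S$ with $g_w<1/(2\#S)$.

\subsection{Places above a fixed place}
\begin{proof}[Proof of Lemma~\ref{lm:fixed}]
Let $\Omega$ be the closure of the set
\[\big\{g_{a_0,v}=g_{a_1,v}=g_{a_2,v}\ge\max\{3\rho_v,\eta\}\big\}\]
in the analytification of $\bar C$ over $\C_v$. The functions $\Phi_i$ are analytic near $\Omega$. On $C$ this is Lemma~\ref{lm:bott}~(3). At a branch at infinity lying in $\Omega$, each $a_i$ has a pole of larger order than all the $u_j$, so that $\varphi(a_i)/a_i$ extends analytically with value $1$. Thus $\Phi_i$ is meromorphic there, and it has no pole since $|\Phi_i|=1$ on the above set.

Cover the compact set $\Omega$ by finitely many closed disks, or connected affinoid domains, near which both $\Phi_i$ are analytic. The places to be counted correspond to $\Gal(\bar K_v/K_v)$-orbits of conjugates of $t$ lying in $\Omega$. At such a conjugate, $\Phi_i$ is a root of unity whose order tends to infinity with the depth. We may thus ignore the domains on which some $\Phi_i$ is constant. On the other ones, the fibers of $\Phi_i$ have bounded cardinality.

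Suppose $v$ is finite. The cyclotomic character of $\Gal(\bar K_v/K_v)$ has open image in $\prod_{p\mid d}\Z_p^\times$. So the number of its orbits on the $d^\nu$-th roots of unity is at most a constant times the number of divisors of $d^\nu$, which is $O(\nu^d)$. Since $\Phi_1$ is Galois equivariant, we get (1).

Suppose $v$ is Archimedean. In each disk, $\{|\Phi_1|=|\Phi_2|=1\}$ is a compact semi-analytic set of dimension at most $1$. Cut it into finitely many points and arcs, so that $\frac1{2\pi}(\arg\Phi_1,\arg\Phi_2)$ maps each arc onto a bounded segment or onto a bounded strictly convex arc. The conjugates of $t$ are mapped to $N^{-1}\Z^2$. A strictly convex arc contains $O(N^{2/3})$ such points, by Jarn\'ik's theorem \cite{Ja}. A segment which contains two rational points lies on a line $e_1x_1+e_2x_2=e_0$ with integral coefficients, and we put $(e_1,e_2)$ in $E$. This proves (2).
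\end{proof}

\subsection{Large primes}
\begin{proof}[Proof of Lemma~\ref{lm:large}]
Choose a uniformizer $s\in K(C)$ at each branch $\fc$. Take $S$ containing the places with $\gamma_v\neq0$, and so large that the following holds for $v\notin S$.
\begin{itemize}
\item Every point of $C(\C_v)$ at which $|a_0|_v>1$ lies in the residue disk of some branch $\fc$.
\item The function $s$ identifies this disk with the open unit disk.
\item On this disk, each non-zero $u_j$ or $a_i$ is a power of $s$ times a unit of $\cO_{K,S}[[s]]$.
\end{itemize}
It is enough to count the escaping places at which $t$ lies in the disk of a given branch $\fc$. If there is one, then the $a_i$ have poles of the same order at $\fc$, larger than those of the $u_j$. By Lemma~\ref{lm:bott} we may write
\[\Phi_i=\alpha_if_i(s),\qquad\alpha_i\in\cO_{K,S}^\times,\quad f_i\in1+s\,\cO_{K,S}[[s]],\]
where $f_i$ has a positive radius of convergence at every place.

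Suppose that $f_1^{e_1}f_2^{e_2}=1$ for some $e\ne0$. Then $\zeta_1^{e_1}\zeta_2^{e_2}$ equals the constant $\alpha_1^{e_1}\alpha_2^{e_2}$, which must be a root of unity. We put a multiple of $e$ in $E$, and all our places are degenerate.

Assume from now on that $f_1$ and $f_2$ are multiplicatively independent. Write $f_1=1+\beta s^q+\cdots$ with $\beta\ne0$, and enlarge $S$ so that $\beta$ is an $S$-unit. Let $w\mid v$ be one of our places, and $s_w:=s(t)\in\C_v$. Then $0<|s_w|<1$ and
\begin{equation}\label{eq:global}
f_i(s_w)^N=\alpha_i^{-N},\qquad i=1,2.
\end{equation}
The point of these equations is that their right-hand sides lie in $K$ and do not depend on $w$. The first one has at most $q$ solutions in the open unit disk, so at most $q$ of our places lie above $v$. It also gives $|s_w|^q=|\alpha_1^{-N}-1|_v$, whence $n_v\log|s_w|^{-1}\gg1$. It remains to bound the set $\Pi$ of places $v$ which occur.

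Set $D:=\lceil N^{1/3}\rceil$. For $0\le i,i'<D$, the coefficient of $s^j$ in $f_1^{iN}f_2^{i'N}$ is an $S$-integer. By Cauchy's inequality, its norm at the places of $S$ is at most $N^{O(j+1)}$. Siegel's lemma over $K$ provides a non-zero $Q\in\cO_K[X,Y]$ of degree less than $D$ in each variable, with $\log|Q|_v\ll nD^2$ for $v\in S$, such that
\[F:=Q(f_1^N,f_2^N)\in\cO_{K,S}[[s]]\]
vanishes at $0$ to order $m\ge\lfloor D^2/2\rfloor$.

\begin{lemma}\label{lm:mult}
The series $F$ is non-zero, and $m\ll D^2$.
\end{lemma}

Let $b$ be the coefficient of $s^m$ in $F$, and set $\xi:=Q(\alpha_1^{-N},\alpha_2^{-N})$. Both are $S$-integers. For $v\in S$ we have
\[\log^+|b|_v\ll nD^2,\qquad\log^+|\xi|_v\ll nD^2+ND.\]
For $v\in\Pi$, equation \eqref{eq:global} gives $F(s_w)=\xi$.

If $\xi=0$, then $|b|_v<1$ for all $v\in\Pi$, and the product formula yields $\#\Pi\ll nD^2$. If $\xi\ne0$, then $|\xi|_v\le|s_w|^m$ for all $v\in\Pi$, and the product formula yields $m\,\#\Pi\ll nD^2+ND$. In both cases $\#\Pi\ll nN^{2/3}$.
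\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:mult}]
We work over $\C$, and normalize $Q$ so that $|Q|=1$. Exchanging $f_1$ and $f_2$ if necessary and changing the coordinate $s$, we may assume that
\[\log f_1=s^q,\qquad\log f_2=\lambda s^q+\beta s^{q'}+O(s^{q'+1}),\]
with new constants $q<q'$, $\beta\in\C$ and $\lambda\in K$. Here either $\beta\ne0$, or $\log f_2=\lambda s^q$ and $\lambda\notin\Q$.

For $z$ in the right half-plane with $|z|\ll D$, put $s=(z/N)^{1/q}$. Then $f_1^N=e^z$ and $f_2^N=e^{G(z)}$, where $G:=N\log f_2$. Fix a large constant $c_2$. For $x$ in the interval $I:=[c_2D,c_2D+1]$, set $z_j:=x+2\pi ij$ with $0\le j<D$. Call $x$ \emph{bad} if $G(z_j)-G(z_{j'})$ is within $e^{-D}$ of $2\pi i\Z$ for some $j\ne j'$.

We claim that the measure of the bad set tends to $0$ as $N\to\infty$. If $G(z)=\lambda z$, this set is empty by Liouville's inequality. Otherwise, put $\alpha:=q'/q>1$. On the rectangle swept out by the $z_j$ we have
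\[|G''/\omega-1|\le\tfrac12,\qquad\omega:=\beta\alpha(\alpha-1)N^{1-\alpha}(c_2D)^{\alpha-2},\]
provided $c_2$ and $N$ are large. Note that $|\omega|\ge N^{-O(1)}$ and $D\omega\to0$. It follows that the map $x\mapsto G(z_j)-G(z_{j'})$ multiplies distances by at least $|\omega|$, and that its image has diameter less than $1$. The bad set therefore has measure at most $2D^2e^{-D}/|\omega|$, which proves the claim.

Choose $D$ points of $I$ which are not bad, at mutual distances at least $1/(4D)$. They give $D$ values of $X=e^z$, and for each of these we have $D$ values of $Y=e^{G(z_j)}$. All values have modulus at most $e^{O(D)}$, and in each of these lists they are $e^{-O(D)}$-separated. By Lagrange interpolation, first in $Y$ and then in $X$, we have $|F|\ge e^{-O(D^2)}$ at one of the corresponding points $s$.

These points lie in a disk $\{|s|^q\ll D/N\}$. On the disk of twice the radius we have $|F|\le e^{O(D^2)}$. The Schwarz lemma gives $2^m\le e^{O(D^2)}$.
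\end{proof}

\section{Collisions in the presence of a critical point of small height}\label{sec:small}

This section contains the main step toward Theorem~\ref{tm:B}.

\begin{theorem}\label{tm:small}
Let $c,a_0,a_1,a_2$ be pairwise independent marked critical points. There is no sequence of distinct parameters $t_j$ such that $h_c(t_j)\to0$ and $a_0,a_1,a_2$ lie in one grand orbit at $t_j$.
\end{theorem}

Write $\mu_{c,v}$ for the curvature measure of $\bar L_c$ at the place $v$. It does not charge the branches at infinity. By \cite{CLT}, for any marked point $a$ which is not persistently pre-periodic,
\begin{equation}\label{eq:mahler}
\bar L_a\cdot\bar L_c=\sum_\fc q_\fc(a)\,h_c(\fc)+\sum_vn_v\int g_{a,v}\,d\mu_{c,v}.
\end{equation}

\begin{lemma}\label{lm:infty}
Let $b$ be a marked point which is not persistently pre-periodic. Then $h_b(\fc)\ge0$ for every branch $\fc$. Equality holds if $b$ or some critical point escapes at $\fc$.
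\end{lemma}

\begin{proof}[Proof of Theorem~\ref{tm:small}]
Suppose that such a sequence exists. Then $h(t_j)$ is bounded. By Lemma~\ref{lm:normal}, we may replace the $a_i$ by iterates which collide at $t_j$, with depths tending to infinity.

The function $g_{c,v}$ vanishes on $\supp\mu_{c,v}$. Thus \eqref{eq:mahler} and Lemma~\ref{lm:infty} give $\bar L_c^2=0$, and in the same way $\bar L_{a_0}^2=0$. By \cite{Yu}, the Galois orbits of the $t_j$ equidistribute to a multiple of $\mu_{c,v}$ at every place.

The height $h_{a_0}+h_c$ is non-negative on $\bar C$, and its essential minimum is positive by \eqref{eq:bogo}. Zhang's inequality \cite{Zh} then gives $(\bar L_{a_0}+\bar L_c)^2>0$, that is $\bar L_{a_0}\cdot\bar L_c>0$. Since $a_0$ is an iterate of a critical point, the first sum in \eqref{eq:mahler} vanishes by Lemma~\ref{lm:infty}. We obtain a place $v$ and a point $y\in C^{\an}_v$ such that
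\[y\in\supp\mu_{c,v}\quad\text{and}\quad g_{a_0,v}(y)>0.\]
The functions $g_{a_i,v}$ agree at the conjugates of the $t_j$, hence at $y$. Iterating the $a_i$ further, we may assume that $g_{a_i,v}>3\rho_v+1$ on a connected neighborhood $U$ of $y$.

\smallskip

Suppose first that $v$ is finite. Let $W$ be the set of escaping places of $K(t_j)$ above $v$ with $g_w\ge1$. A positive proportion of the conjugates of $t_j$ lie in $U$, so $m(W)\gg1\gg h(t_j)$. If $\nu$ is the least of the three depths, Theorem~\ref{tm:lower} and Lemma~\ref{lm:fixed}~(1) give
\[d^{\nu/75}\ll\#W\ll\nu^d.\]
This is absurd, since $\nu\to\infty$.

\smallskip

Suppose now that $v$ is Archimedean. At the conjugates of the $t_j$ in $U$, the function $\Phi_1$ takes as values roots of unity of unbounded order. So it is not constant, and $\supp\mu_{c,v}\cap U\subset\{|\Phi_1|=1\}$. After shrinking $U$, the open set $U\setminus\{|\Phi_1|=1\}$ has finitely many components. The sequence $P^n(c)$ is normal on each of them.

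If $c$ is attracted by a cycle of period $p$ at some point of a component, then $P^{n+p}(c)-P^n(c)\to0$ on the whole component, by Vitali's theorem. The periods of the attracting cycles which attract $c$ are therefore bounded on $U$.

On the other hand, $P^n(c)$ is not normal at $y$. By Montel's theorem, $y$ is accumulated by parameters at which $c$ is periodic. Their periods are unbounded, since $c$ is not persistently periodic. This is again a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:infty}]
Suppose that $b$ escapes at $\fc$. For $j$ large we have $g_{b,v}=d^{-j}\log|P^j(b)|_v+o(1)$ near $\fc$ at every place. Hence $h_b(\fc)=0$, by the product formula applied to the leading coefficient of $P^j(b)$ at $\fc$ (compare \cite[\S3]{FG1}).

Otherwise $h_b(\fc)=\sum_vn_vg_{b,v}(\fc)\ge0$. Assume that a critical point escapes at $\fc$. We show that $g_{b,v}(\fc)=0$ for all $v$, see also \cite{FG2}. After a base change, we may write $P(z)-z_1=\prod_{i=1}^d(z-z_i)$, where $z_1$ is a fixed point. Let $|\cdot|_s$ be the $s$-adic norm at $\fc$, and set $\delta:=\max|z_i-z_j|_s$.

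We have $\delta>1$. Indeed, otherwise $P$ would have good reduction in residual characteristic $0$, and no critical point would escape. Points with $|z-z_1|_s>\delta$ escape, so $x_n:=P^n(b)$ satisfies $\prod_i|x_n-z_i|_s\le\delta$. For each $n$ we can thus find $i$ and $j$ with $|x_n-z_i|_s<\delta=|z_i-z_j|_s$. The function
\[\chi_n:=(x_n-z_j)/(z_i-z_j)\]
then takes the value $1$ at $\fc$.

If $g_{b,v}(\fc)>0$, then $g_{b,v}>0$ on a small closed disk around $\fc$, which we choose independently of $n$. Since $z_j$ is pre-periodic, $1/\chi_n$ is analytic on this disk. But $1/\chi_n\to0$ uniformly on its boundary, which contradicts the maximum principle.
\end{proof}

\section{Intersections with special subvarieties}\label{sec:proofs}

We now prove the theorems of the introduction. A transcendental parameter satisfies only those relations which hold on the whole curve, so it is enough to consider algebraic ones.

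\subsection{Proof of Theorem~\ref{tm:D}}
The heights $h_{a_i}(t)$ are equal, so by \eqref{eq:bogo} they are $\gg h(t)$ outside a finite set. After replacing the $a_i$ by a fixed iterate, the escaping places have mass at least $h(t)$. We conclude by Theorem~\ref{tm:lower} and Lemma~\ref{lm:trivial}. At the finitely many remaining parameters, $n$ is bounded.\qed

\subsection{Proof of Theorem~\ref{tm:C}}
Let $\kappa$ be such that every coloring of the edges of the complete graph on $\kappa-1$ vertices with $2201$ colors contains a monochromatic complete graph on $11$ vertices. Suppose that the theorem fails. By Lemma~\ref{lm:normal}, we get $\kappa-1$ pairwise independent marked points colliding along a sequence of parameters. Their depths tend to infinity, and the escaping places have mass at least $h$.

Let $\nu$ be the least depth. By Lemma~\ref{lm:trivial}, there are $O(d^\nu)$ escaping places. Theorem~\ref{tm:lower} then shows that every triple contains a pair of depth at most $76\nu$, once $\nu$ is large.

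Cover $[\nu,76\nu]$ by $2200$ intervals of the form $[(1-\frac1{500})x,x]$. Color each pair by an interval containing its depth, and use one more color for the depths larger than $76\nu$. No triangle has this last color. After extracting, we thus find points $a_0,\dots,a_{10}$ whose depths all lie in $[n-\ell,n]$, with $\ell\le n/500$ and $n\to\infty$.

Apply Proposition~\ref{pr:upper} to $a_0,a_1,a_2$, and let $W$ be the set of places which are not discarded. Then $m(W)\ge h/2$. Set $k:=\lfloor n/13\rfloor$ and
\[\Sigma:=\{\zeta^{d^{n-k}},\ \zeta\in\Sigma(W)\}.\]
An element of $\Sigma$ consists of $\zeta_0=1$ and of ten $d^k$-th roots of unity. Those arising from degenerate places satisfy one of finitely many fixed relations, so there are $O(d^{9k})$ of them. Each of the other places contributes at most $d^k$ elements. Hence
\[\#\Sigma\ll d^{9k}+n\,d^{2n/3}d^k\ll d^{9.7k}.\]
On the other hand, Proposition~\ref{pr:runge} with $r=10$ gives
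\[\#\Sigma\gg d^{10(k-\ell)}\gg d^{9.74k}.\]
This is a contradiction.\qed

\subsection{Proof of Theorems~\ref{tm:A} and~\ref{tm:B}}
We recall the criterion of \cite[Theorem 1.5]{JX2}: a subvariety $Z$ is special if and only if at most $\dim Z$ critical points are independent at its generic point. Having an orbit contained in a hypersurface of given degree is a closed condition. So this bound then holds at every point of $Z$.

By the same criterion, the components of the hypersurfaces $\{P^m(c)=P^n(c')\}$ are special. So are the loci of monic centered polynomials of the form $z^jR(z^m)$ with $m\ge2$, which we call symmetric.

\begin{lemma}\label{lm:MS}
Let $Q$ be a monic centered complex polynomial of degree $d\ge5$ which has $d-1$ distinct critical values and is not symmetric. If none of the points $z_1,\dots,z_r$ is pre-periodic, and no two of them lie in the same grand orbit, then they are independent.
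\end{lemma}

Let $C$ be as in Theorem~\ref{tm:A}. It lies in none of the above loci. We may therefore replace it by a curve as in \S\ref{sec:basics}, on which $P$ is centered, all critical points are marked, and every $P_t$ satisfies the assumptions of Lemma~\ref{lm:MS}. Applying the lemma at a transcendental parameter, we see that the critical points are independent. The first assertions of the two theorems now follow from Theorems~\ref{tm:C} and~\ref{tm:small}.

By \eqref{eq:bogo}, outside a finite set at most one critical point of $P_t$ is pre-periodic. Outside a larger finite set, the others lie in at least $(d-2)/\kappa$ distinct grand orbits, and in at least $(d-2)/2$ of them if one critical point is pre-periodic. By Lemma~\ref{lm:MS}, the polynomial $P_t$ has that many independent critical points. So every special subvariety containing $P_t$ has at least that dimension.\qed

\begin{proof}[Proof of Lemma~\ref{lm:MS}]
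The monodromy group of $Q$ is $S_d$. So $Q$ is indecomposable, and it is conjugate neither to a monomial nor to plus or minus a Chebyshev polynomial.

Suppose that the points are dependent. By Medvedev and Scanlon \cite[Proposition 2.21 and Theorem 6.24]{MS}, there exist $i\ne j$, an integer $n$, and a non-constant polynomial $R$ commuting with an iterate of $Q$, such that $Q^n(z_j)=R(Q^n(z_i))$. The Julia set of $Q$ is totally invariant under $R$.

As $Q$ is not symmetric, no non-trivial affine map preserves this Julia set \cite{Be}. By \cite{SS}, the polynomials having this Julia set are then the iterates of a single polynomial. This polynomial is $Q$, by indecomposability. Hence $R=Q^m$ for some $m\ge0$, and $z_i$ and $z_j$ lie in the same grand orbit.
\end{proof}

\end{document}
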